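\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\dd}{{\mathfrak d}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
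\numberwithin{equation}{section}

\begin{document}

\title[The non-generic blow-up manifold in the energy space]{The non-generic blow-up manifold for the critical NLS in 1-d, and the optimality of the energy space.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the $L^2$-critical equation
\begin{equation}\label{NLS}
i\partial_t\psi+\partial_x^2\psi=-|\psi|^4\psi,\qquad x\in\R .
\end{equation}
It is locally well-posed in $H^1$, with smooth dependence on the data, and it conserves
\[
M(\psi)=\|\psi\|_2^2,\qquad E(\psi)=\tfrac12\|\psi_x\|_2^2-\tfrac16\|\psi\|_6^6 .
\]
A solution \emph{scatters} if it is global for $t\ge0$ and belongs to $L^6([0,\infty)\times\R)$. This is an open condition on the data in $L^2$, see \cite[\S3]{KV}. Let $Q(y)=3^{1/4}\cosh^{-1/2}(2y)$ be the ground state, so that $Q''-Q+Q^5=0$. Solutions with $M(\psi)<M(Q)$ are global \cite{Wei1}, whereas the pseudo-conformal image of $e^{it}Q$,
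\begin{equation}\label{explicit}
(T-t)^{-\frac12}\,e^{\frac{i}{T-t}-\frac{ix^2}{4(T-t)}}\,Q\Big(\frac{x}{T-t}\Big),\qquad T>0,
\end{equation}
blows up with $\|\psi_x\|_2\sim(T-t)^{-1}$. The images of \eqref{explicit} under phase shifts, translations, Galilei transformations and scalings will be called \emph{explicit solutions}. The stable blow-up rate is a different one. It was predicted in \cite{LPSS} and first realized by Perelman \cite{Per}, and its theory is due to Merle and Rapha\"el. We shall quote the following part of that theory.

\begin{theorem}[\cite{MR1,MR2,MR3,Ra}; see also \cite{MMRS}]\label{MR}
There is $\alpha^*>0$ such that an $H^1$ solution with $M(Q)<M(\psi)<M(Q)+\alpha^*$ which blows up at a finite time $T$ satisfies, as $t\to T$, either
\begin{equation}\label{loglog}
\|\psi_x(t)\|_2\sim\sqrt{\frac{\log|\log(T-t)|}{T-t}}
\end{equation}
or $\|\psi_x(t)\|_2\gtrsim(T-t)^{-1}$. In both cases $\psi(t)$ converges in $L^2$ after subtraction of a modulated copy of $Q$ of width $\sim\|\psi_x(t)\|_2^{-1}$.
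\end{theorem}

Bourgain and Wang \cite{BW} constructed solutions which behave like \eqref{explicit} plus a smooth wave that is very flat at the singular point. The following conjecture is recorded in \cite{KS2}.

\begin{conj}[G. Perelman]\label{conj}
Blow-up of the type \eqref{explicit} takes place along a codimension one manifold of data.
\end{conj}

The work closest to ours is that of Krieger and Schlag \cite{KS2}. They take a small, very smooth and rapidly decaying perturbation of an explicit solution, lying in the continuous spectral subspace, and they show that a quadratically small correction restores this type of blow-up. The correction comes from the Schauder--Tychonoff theorem and is not shown to depend continuously on the perturbation. Merle, Rapha\"el and Szeftel \cite{MRS} later proved, in two dimensions, that small radial Bourgain--Wang solutions lie on a curve of data with scattering on one side and \eqref{loglog} on the other. The existence of the manifold is the first open problem on \eqref{NLS} listed in the survey \cite{MMRS}. For other $L^2$-critical models we mention the $C^1$ threshold manifold for gKdV in a weighted space \cite{MMNR}, and the Lipschitz blow-up manifold for the Chern--Simons--Schr\"odinger equation in $H^5$ \cite{KK}.

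We shall prove Conjecture~\ref{conj} in the energy space, with a $C^1$ manifold, near \emph{every} solution of the following kind.

\begin{defi}\label{nongeneric}
A solution $\psi\in C([0,T);H^1)$, $T<\infty$, \emph{blows up non-generically} if
\begin{equation}\label{onebubble}
\psi(t,x)=e^{i\gamma(t)}\lambda(t)^{-\frac12}Q\Big(\frac{x-x_0(t)}{\lambda(t)}\Big)+\tilde R(t,x),\qquad \lambda(t)\sim T-t,
\end{equation}
where $\tilde R$ concentrates no mass: $\lim_{d\to0}\limsup_{t\to T}\sup_{x}\|\tilde R(t)\|_{L^2(x-d,x+d)}=0$.
\end{defi}

No smallness, symmetry, decay or extra smoothness is required. The definition covers the solutions of \cite{BW} and \cite{KS2}. By Theorem~\ref{MR} it also covers every solution in the mass range of that theorem with $\|\psi_x\|_2\sim(T-t)^{-1}$.

\begin{theorem}\label{Main}
Let $\psi^*$ blow up non-generically at time $T^*$. There exist a neighborhood $\calU$ of $\psi^*(0)$ in $H^1(\R)$, a time $T'>T^*$ and a function $\Psi\in C^1(\calU;\R)$, with $\Psi(\psi^*(0))=0$ and $d\Psi\neq0$ everywhere, such that the solution $\psi$ with datum $\psi_0\in\calU$ behaves as follows.
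\begin{itemize}
\item[$(0)$] If $\Psi(\psi_0)=0$, it blows up non-generically at a time $T<T'$. In \eqref{onebubble} one can take $\tilde R$ bounded in $H^1$, $\lambda(t)/(T-t)\to\ell_\infty>0$ and $x_0(t)\to x_\infty\in\R$. The numbers $T,\ell_\infty,x_\infty$ depend continuously on $\psi_0$.
\item[$(+)$] If $\Psi(\psi_0)>0$, it blows up at a time $T<T'$, and
\[
\|\psi_x(t)\|_2\les|\log(T-t)|^{\frac23}(T-t)^{-\frac12}\quad\text{as }t\to T.
\]
If $M(\psi_0)<M(Q)+\alpha^*$, it obeys \eqref{loglog}.
\item[$(-)$] If $\Psi(\psi_0)<0$, it exists on $[0,T']$.
\end{itemize}
If $\psi^*$ is an explicit solution, then $\calU$ can be chosen so that all solutions in $(+)$ obey \eqref{loglog} and all solutions in $(-)$ scatter.
\end{theorem}

Restricting $\Psi$ gives the same statement in any Banach space which is continuously and densely embedded in $H^1$ and contains $\psi^*(0)$, for instance in $H^\sigma$, $\sigma\ge1$. Below $H^1$ the threshold folds over, and the statement becomes false.

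\begin{theorem}\label{Sharp}
There exist an explicit solution $S$ and data $\varphi_j$ leading to non-generic blow-up, bounded in $H^1$ and converging to $S(0)$ in $H^\sigma$ for all $\sigma<1$, with the following property. Let $e\in H^1$ and $\mathrm{Re}\int e\,\overline{S(0)}>0$. If $j$ is large and $0<h<h_0(j,e)$, then the solution with datum $\varphi_j+he$ scatters, and the solution with datum $\varphi_j-he$ obeys \eqref{loglog}.

Consequently, for $0\le\sigma<1$, no neighborhood of $S(0)$ in $H^\sigma$ is divided by a Lipschitz graph over a closed hyperplane in such a way that $H^1$ data above the graph blow up in finite time and $H^1$ data below it are global.
\end{theorem}

{\bf Remark:} Near an explicit solution, $\{\Psi=0\}$ is exactly the set of data which blow up at the rate $(T-t)^{-1}$. In particular it contains the data of \cite{KS2}, once their smallness parameter is small enough. We do not address regularity of the manifold beyond $C^1$, and for large mass we claim in case $(+)$ only the stated upper bound.
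\medskip

The argument has four stages. Below, $s$ is the rescaled time and $\eps$ is the radiation in the frame of the soliton. One has $\lambda\sim s^{-1}$.
\medskip

{\bf Stage A: A normal form for the unstable mode.}
The linearized flow conserves a quadratic form $N(\eps)$ which differs from $\|\eps\|_2^2$ by a localized term. We measure the unstable mode by a multiple $F$ of $M(\psi)-M(Q)-N(\eps)$. Its derivative is cubic and localized. This takes over the role of the symplectic cancellation in \cite{KS2}. The operator lemma behind it is a variant of a device of Buslaev and Perelman \cite{BP}, and the reduced ODE system is the one familiar from \cite{LPSS,MRS}.
\medskip

{\bf Stage B: Local decay from the energy alone.}
We replace pointwise decay by Kato smoothing, as was done for stable solitons in \cite{Miz,Cu}. The estimate which matches $\dot H^1$ turns out to be an $L^4_s$ bound.
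\medskip

{\bf Stage C: Removing the phase.}
The phases of neighboring solutions separate rapidly, and this is the obstruction met in \cite{KS2}. In the linearized equation we compensate by rotating the radiation with a complex structure which commutes with the linear flow. The terms that remain are integrated by parts in time.
\medskip

{\bf Stage D: Invariant cones, and one resonance.}
What survives is a triangular ODE system, perturbed by a resonant three-wave interaction which scales exactly like the $H^1$ norm. Near the blow-up time it is small, and a cone argument in the manner of Hadamard gives Theorem~\ref{Main}. It does not vanish identically, and this gives Theorem~\ref{Sharp}.

\section{Background material on the linearized operator.}

We regard $L^2(\R;\mathbb C)$ as a real Hilbert space with $(f,g)=\mathrm{Re}\int f\bar g$. Operators are real linear. Put $\Lambda=\frac12+y\partial_y$ and
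\[
\|f\|_{H^j_p}=\|\la y\ra^pf\|_{H^j},\qquad L^2_p=H^0_p,\qquad \|f\|_\calE=\|f'\|_2+|f(0)| ,
\]
so that $\|f\|_{H^1_{-2}}\les\|f\|_\calE$. The linearization at $e^{it}Q$ is $\partial_sf=Af$, where
\[
A=-i\calL=A_0+V,\qquad A_0=-i(1-\partial_y^2),\qquad Vf=iQ^4(3f+2\bar f).
\]
Acting on pairs $(f,\bar f)$, it is $i\calH$, with $\calH$ the matrix operator of \cite{KS2}. Let $\rho$ be the real even Schwartz function with $\calL\rho=\frac14y^2Q$. Since $\calL\Lambda Q=-2Q$, we have $2(Q,\rho)=c_Q:=\frac14\|yQ\|_2^2$. The following facts come from \cite{Wei2,Per,KS1}. Part (ii) is in \cite{Wei2}, and (i), (iii) are collected in \cite[\S2]{KS2}.

\begin{theorem}\label{known}
{\rm(i)} The spectrum of $\calH$ is $\{0\}\cup\{\omega\in\R:|\omega|\ge1\}$. The root space $\calN$ of $A$ has the basis $iQ,\Lambda Q,Q',iyQ,iy^2Q,\rho$. With $X=(i\calN)^\perp$ one has the invariant splitting $L^2=\calN\oplus X$. We denote the projections by $P_d$ and $P_c$.

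{\rm(ii)} $(\calL f,f)\sim\|f\|_{H^1}^2$ on $X\cap H^1$.

{\rm(iii)} $\|e^{sA}P_cf\|_2\les\|f\|_2$ and $\|\la y\ra^{-1}e^{sA}P_cf\|_\infty\les|s|^{-\frac32}\|\la y\ra f\|_1$.
\end{theorem}

The operator $A$ is skew-adjoint on $X\cap H^1$ for the inner product $(\calL\cdot,\cdot)$. Write its polar decomposition as
\[
A=-\calJ\Omega,\qquad \Omega=|A|\ge1,\qquad\calJ^2=-1 .
\]
On $X$ we have $\|\Omega^{j/2}f\|_{H^1}\sim\|f\|_{H^{j+1}}$ for even integers $j$, and hence for all $j$ by interpolation. Therefore
\[
N(f,g):=(\calL\Omega^{-1}f,g)=(\calJ f,ig)
\]
is an inner product on $X$ equivalent to that of $L^2$, for which $\Omega$ is self-adjoint and $\calJ$ is skew. We extend $\calJ$ and all functions of $\Omega$ by zero on $\calN$. Then $N(f,g)=(\calJ f,ig)=N(P_cf,P_cg)$ on all of $L^2$. Write $N(f)=N(f,f)$ and, for $\nu\ge1$,
\[
K=\calJ-i,\qquad \Pi_\nu=\frac{\Omega-1}{\Omega+\nu},\qquad \Pi^0_\nu=\frac{-\partial_y^2}{1+\nu-\partial_y^2}.
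\]
Call an operator \emph{local} if it is bounded from $H^j_{-p}$ to $H^{j+1}_p$ for all $j\in\mathbb Z$ and $p\ge0$.

\begin{lemma}\label{local}
$K$ is local, and so is $\Pi_\nu-\Pi_\nu^0$, uniformly in $\nu\ge1$.
\end{lemma}

\begin{proof}
For $\tau\in\R$ let $\calR=(\tau-A)^{-1}P_c$ and $\calR_0=(\tau-A_0)^{-1}$. By the spectral theorem, $\calJ=-\frac1\pi\,\mathrm{p.v.}\!\int\calR\,d\tau$ and $i=-\frac1\pi\,\mathrm{p.v.}\!\int\calR_0\,d\tau$. The resolvent identity gives
\[
\calR-\calR_0=-\calR_0P_d+\calR_0(VP_c+V\calR V)\calR_0 .
\]
The first term contributes $-iP_d$ to $K$. The bracket is uniformly bounded from $H^j_{-p}$ to $H^j_p$. The Fourier multiplier $\calR_0$ has norm $O(\la\tau\ra^{-1+k/2})$ from $H^j_{\pm p}$ to $H^{j+k}_{\pm p}$ for $k=0,1$. So the second term is $O(\la\tau\ra^{-3/2})$ as a local operator, and is integrable.

It follows that $\Omega=\calJ A=1-\partial_y^2+U$, where $U=KA+iV$ maps $H^j_{-p}$ to $H^{j-1}_p$. Now let $\calR=(\Omega+\nu)^{-1}P_c$ and $\calR_0=(1+\nu-\partial_y^2)^{-1}$. Then
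\[
\Pi_\nu-\Pi^0_\nu=-P_d+(1+\nu)\calR_0\big[P_d+U(P_c-\calR U)\calR_0\big].
\]
Uniformly in $\nu$, the operator $(1+\nu)\calR_0$ is bounded on weighted spaces, $\calR_0$ gains two derivatives on them, and $\calR$ maps $H^j$ to $H^{j+2}$. This proves the claim.
\end{proof}

Thus $\calJ$ and $\Pi_\nu$ are bounded on all $H^j_{\pm p}$, and $\|\Pi_\nu f\|_{H^1}\les\|f\|_\calE$. Moreover $N(f)=\|f\|_2^2+(Kf,if)$. Hence the form
\[
D(f):=(\calL f,f)-N(f)
\]
is $\|f'\|_2^2$ plus a form which is bounded on every $L^2_{-p}$. On $X$ it equals $N((\Omega-1)f,f)$.

\begin{lemma}\label{group}
For $j=0,1$ we have $\|e^{sA}P_c\|_{H^j_2\to H^j_{-2}}\les\la s\ra^{-3/2}$. For $f\in X\cap H^1$ and $0<\vartheta\le1$,
\begin{gather}
D(f)\sim\|f\|_\calE^2,\qquad \|f\|_{L^2_{-2}}\les\vartheta^{\frac14}\|f\|_\calE+\vartheta^{-1}\|\Pi_1f\|_2,\label{Hardy}\\
\|e^{sA}f\|_{L^2_sH^j_{-2}}\les\|f\|_{H^j},\qquad \|e^{sA}f\|_{L^4_sH^1_{-2}}\les\|f\|_\calE .\label{Kato}
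\end{gather}
\end{lemma}

\begin{proof}
The decay for $j=0$ follows from Theorem~\ref{known}(iii). Commuting with $A$ gives $j=2$, and interpolation gives $j=1$. For the same reason it suffices to prove the first bound in \eqref{Kato} for $j=0$.

Consider $W=\la y\ra^{-2}:(X,N)\to L^2$. Its adjoint is $W^*\phi=-\calJ(i\la y\ra^{-2}\phi)$, which lies in $L^2_2$. Let $\|\phi\|_2=1$, and let $m$ be the spectral measure of $\Omega$ at $W^*\phi$. Then
\[
\int\cos(s\omega)\,dm(\omega)=(We^{sA}W^*\phi,\phi)=O(\la s\ra^{-\frac32}).
\]
So the even extension of $m$ has a bounded $C^{1/2}$ density, which vanishes on $[-1,1]$. Consequently
\begin{equation}\label{density}
\|W\chi(\Omega)\|^2\les\int_1^\infty|\chi(\omega)|^2\min(1,\sqrt{\omega-1})\,d\omega .
\end{equation}
Taking $\chi=(\omega-1)^{-1/2}\mathbf 1_{[1,1+\vartheta]}$, we find
$\|Wf\|_2\les\vartheta^{1/4}D(f)^{1/2}+\vartheta^{-1}\|\Pi_1f\|_2$.
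For $\vartheta=1$ this gives $\|Wf\|_2^2\les D(f)$, and then $\|f'\|_2^2\les D(f)$. This proves \eqref{Hardy}.

Next we complexify, so that $A=i\calH$ with $\calH$ self-adjoint and $|\calH|=\Omega$. Kato's criterion \cite[Theorem XIII.25]{RS} says that an operator $W'$ satisfies $\|W'e^{is\calH}f\|_{L^2_sL^2}\les\|f\|$ as soon as $\|W'\mathbf 1_J(\calH)\|^2\les|J|$ for all intervals $J$. By \eqref{density} it applies to $W$, which gives the first bound in \eqref{Kato}, and also to $W'=W(\Omega-1)^{-1/4}$. If $f$ has spectrum in $\pm\calH\ge1$, then
\[
|\partial_s|^{\frac14}\big(e^{\mp is}We^{is\calH}f\big)=e^{\mp is}W'e^{is\calH}(\Omega-1)^{\frac12}f .
\]
The embedding $\dot H^{1/4}_s\subset L^4_s$ now yields $\|e^{sA}f\|_{L^4_sL^2_{-2}}\les D(f)^{1/2}$. To include the derivative, split $f$ at $\Omega=2$. For the low part $f_l$, apply the last bound to $f_l$ and $Af_l$. The high part has $H^1$ norm $\les D(f)^{1/2}$, and we interpolate between $L^2_sH^1_{-2}$ and $L^\infty_sH^1$.
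\end{proof}

\begin{proposition}\label{linear}
Let $I$ be a compact interval and $s_1$ one of its endpoints. Let $\calG=ic_0(s)+c_1(s)\Lambda+c_2(s)\partial_y$, with real continuous coefficients, $\sup_I|c_0|$ sufficiently small, and $\int_I(|c_1|+|c_2|)\les1$. If $z\in C(I;H^1)$ solves $z_s=(A+\calG)z+f_1+f_2$, then on $I$
\begin{align}
\|z\|_{L^\infty L^2}+\|z\|_{L^2L^2_{-2}}&\les\|z(s_1)\|_2+\|P_dz\|_{L^2\cap L^\infty}+\|f_1\|_{L^2L^2_2}+\|f_2\|_{L^1L^2},\label{L2est}\\
\|z\|_{L^4H^1_{-2}}&\les\|z\|_{L^\infty\calE}+\|P_dz\|_{L^4}+\|f_1\|_{L^4H^1_2}+\|f_2\|_{L^1\calE}.\label{L4est}
\end{align}
\end{proposition}

\begin{proof}
After a bounded number of subdivisions we may assume that $\sup|c_0|+\int(|c_1|+|c_2|)\le c_*\ll1$. Write $z(s,y)=L^{1/2}\tilde z(\tilde s,Ly+y_0)$, where $L_s=c_1L$, $\partial_sy_0=c_2L$, $\partial_s\tilde s=L^2$, and $(L,y_0)=(1,0)$ at $s_1$. This changes all the norms above by bounded factors, and
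\[
\partial_{\tilde s}\tilde z=A\tilde z+i\tilde c\tilde z+\tilde V\tilde z+\tilde f_1+\tilde f_2,\qquad |\tilde c(\tilde s)|+\|\tilde V\|_{H^j_{-2}\to H^j_2}\les c_* .
\]
Following \cite{BP}, we write $i=\calJ-K$ in the term $i\tilde c\tilde z$. Then
\[
\partial_{\tilde s}P_c\tilde z=(A+\tilde c\calJ)P_c\tilde z+P_c\big((\tilde V-\tilde cK)\tilde z+\tilde f_1+\tilde f_2\big).
\]
The propagator of $A+\tilde c\calJ$ is that of $A$ times $\cos(\int\tilde c)+\calJ\sin(\int\tilde c)$, so it obeys the bounds of Lemma~\ref{group}. In Duhamel's formula, treat the datum and $\tilde f_2$ by \eqref{Kato} and Minkowski's inequality. Treat the other terms by Young's inequality with the kernel $\la s\ra^{-3/2}$ and, for the $L^\infty L^2$ norm, by the dual of the first bound in \eqref{Kato}. Finally, $\|P_d\tilde z\|\les\|P_dz\|+c_*\|z\|_{L^2_{-2}}$. All terms carrying a factor $c_*$ can be absorbed.
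\end{proof}

\section{Setting up the equations}

\subsection{Algebraic manipulations; the modulation parameters and the excess mass.}

Fix $M_0>M(Q)$. Implicit constants may depend on $M_0$. Given parameters $\gamma,\lambda,x_0,b,\beta$ with $\lambda>0$, put
\[
\Theta(y)=\beta y-\tfrac b4y^2,\qquad (gf)(x)=e^{i\gamma}\lambda^{-\frac12}(e^{i\Theta}f)\Big(\frac{x-x_0}\lambda\Big).
\]
We use the ansatz
\begin{equation}\label{ansatz}
\psi=g(Q+a\rho+\eps),\quad P_d\eps=0,\qquad r:=e^{i\Theta}\eps,\qquad R:=g\eps .
\end{equation}
The functions $r$ and $R$ lie in $H^1$, whereas $\eps$ need not. Let $\|R\|_{ul}=\sup_x\|R\|_{L^2(x-1,x+1)}$. For a small $\alpha=\alpha(M_0)$, the \emph{tube} $\calT$ consists of all $\psi\in H^1$ with $M(\psi)<M_0$ and $|E(\psi)|<1$ which have a decomposition \eqref{ansatz} with
\[
\dd(\psi):=\lambda+|a|+|b|+|\beta|+\|r\|_\calE+\|R\|_{ul}<\alpha .
\]
The derivative of $(g,a)\mapsto g(Q+a\rho)$ at $(\mathrm{id},0)$ is an isomorphism onto $\calN$. By the implicit function theorem, $Q+\tilde r$ has a decomposition \eqref{ansatz} whenever $\|\tilde r\|_\calE$ is small, with $(g,a)$ within $O(\|\tilde r\|_\calE)$ of $(\mathrm{id},0)$. It is locally unique. In $\calT$ it is unique, with $\gamma$ taken modulo $2\pi$, because $\|r\|_\infty$ is small and this determines $\lambda,x_0,\gamma$ approximately. The set $\calT$ is open, the parameters are smooth functions of $\psi$, and $\eps$ is continuous with values in $H^1_{-4}$ and $C^1$ with values in $L^2_{-6}$. We measure local size by
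\[
n=|a|+\|r\|_{H^1_{-2}},\qquad n_0=|a|+\|r\|_{L^2_{-2}} .
\]
Note that $\|\eps-r\|_{H^1_{-4}}\les(|b|+|\beta|)n$ and $\|P_dr\|\les(|b|+|\beta|)\|r\|_{L^2_{-2}}$.

For a solution in $\calT$ let $ds=\lambda^{-2}dt$, $\ell=b/\lambda$ and $v=\beta/\lambda$. Define $m_0,\dots,m_4$ by
\begin{equation}\label{mod}
\begin{gathered}
\gamma_s=1+\beta^2+\beta m_2-m_0,\qquad \lambda_s/\lambda=-b+m_1,\qquad \partial_sx_0/\lambda=2\beta+m_2,\\
\lambda v_s=-m_3-\tfrac12bm_2,\qquad \lambda\ell_s=a+m_4+bm_1 .
\end{gathered}
\end{equation}
A direct computation gives $\lambda^2g^{-1}(\partial_t-i\partial_x^2)g=\partial_s-A_0-\calM$, where
\[
\calM=im_0+m_1\Lambda+m_2\partial_y+im_3y+\tfrac i4(a+m_4)y^2 .
\]
Let $\mathrm{NL}(z)=|Q+z|^4(Q+z)-Q^5-Q^4(3z+2\bar z)$. Since $A\rho=-\frac i4y^2Q$, equation \eqref{NLS} becomes
\begin{equation}\label{epseq}
\begin{gathered}
\eps_s=(A+\calM)\eps+i|\eps|^4\eps+\ff,\\
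\ff=-a_s\rho+(\calM-\tfrac i4ay^2)Q+a\calM\rho+i\,\mathrm{NL}(a\rho+\eps)-i|\eps|^4\eps .
\end{gathered}
\end{equation}

Call a multilinear form \emph{admissible} if, for every $p$, it is bounded when any two (or fewer) of its arguments are measured in $L^2_{-p}$ and the others in $H^1_{-p}$. Examples are $(\phi,\eps^j\bar\eps^k)$ with $\phi$ Schwartz, $(K\eps,|\eps|^4\eps)$, and $(K\eps,\mathcal D\eps)$ with $\mathcal D$ a first order operator with polynomial coefficients. Products of admissible forms are admissible. We say that $\Phi(a,\eps)$ has \emph{order} $k\ge2$ if it is a smooth function of $a$ and of finitely many admissible forms in $\eps$, and every monomial in its Taylor series has degree at least $k$ in $(a,\eps)$. Let $\Phi_k$ denote the part of $\Phi(0,\eps)$ of degree $k$. Then, for every $p$,
\begin{equation}\label{order}
\begin{gathered}
|\Phi|\les n_0^2n^{k-2},\qquad |d\Phi[\dot a,\dot\eps]|\les n^{k-1}(|\dot a|+\|\dot\eps\|_{L^2_{-p}}),\\
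|\partial_\eps(\Phi-\Phi_k)[\dot\eps]|\les(|a|n^{k-2}+n^k)\|\dot\eps\|_{L^2_{-p}} .
\end{gathered}
\end{equation}

Apply $P_d$ to \eqref{epseq}. As $P_d\eps_s=P_dA\eps=0$, we obtain a linear system for $m_0,\dots,m_4,a_s$. Its matrix is an $O(n)$ perturbation of a fixed invertible one, and its right-hand side has order two. Hence $m_0,\dots,m_4,a_s$ are functions of $(a,\eps)$ of order two. Every term of $\ff$ contains a Schwartz factor, so
\begin{equation}\label{fbound}
\|\ff\|_{H^1_p}\les n^2,\quad\|\ff\|_{L^2_p}\les nn_0,\quad \|d\ff[\dot a,\dot\eps]\|_{L^2_p}\les n(|\dot a|+\|\dot\eps\|_{L^2_{-p}}).
\end{equation}

We now introduce the \emph{excess mass} $F$ by
\begin{equation}\label{Fdef}
c_QF:=M(\psi)-M(Q)-N(\eps)=c_Qa+a^2\|\rho\|_2^2+2a(\rho,\eps)-(K\eps,i\eps).
\end{equation}
Thus $F-a$ has order two. If $z_s=(A+\calM)z+\phi$, with $gz\in C_sH^1$ and $\phi\in L^1_sL^2$, then
\begin{equation}\label{Nid}
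\tfrac12\partial_sN(z)=(Kz,i\calM z)+N(z,\phi).
\end{equation}
Indeed, $\frac12\partial_s\|z\|_2^2=(Vz+\phi,z)$, as one sees by passing to $gz$. Moreover $(Vz,z)+(Kz,iAz)=0$, since for Schwartz $z$ this is $N(z,Az)$. Applying \eqref{Nid} to $\eps$ and using conservation of mass, we get the basic identity
\begin{equation}\label{Feq}
F_s=\calC(a,\eps),\qquad\calC\text{ of order three}.
\end{equation}
Because $N(\eps,\calN)=0$, the cubic part of $\calC$ is
\begin{equation}\label{C3}
\calC_3(\eps)=\frac2{c_Q}\,d\calP(\eps)[\calJ\eps],\qquad \calP(z)=\int Q^3\Big(\tfrac43(\mathrm{Re}\,z)^3+2|z|^2\,\mathrm{Re}\,z\Big)dy .
\end{equation}
Here $\calP(z)$ is the cubic part of $\frac16\|Q+z\|_6^6$.

\subsection{Analysis of the radiation part.} Put $\mu=(\lambda^2+|F|)^{1/2}$.

\begin{lemma}\label{energy}
In $\calT$ we have $|b|+|\beta|+\|r\|_\calE+n\les\mu$, $|a|\les\mu^2$ and $F\ge-C\lambda^2$.
\end{lemma}

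\begin{proof}
Expand $2\lambda^2E(\psi)+M(\psi)-N(\eps)$ around $Q$. The terms linear in $a\rho+\eps$ alone vanish by the equation for $Q$. The terms $b(i\Lambda Q,\eps)$ and $\beta(iQ',\eps)$ vanish because $\eps\in X$. This leaves
\begin{equation}\label{Eid}
\begin{split}
2\lambda^2E+c_QF={}&c_Qb^2+M(Q)\beta^2+D(r)-\tfrac13\|r\|_6^6\\
&+O\big(n(|a|+n^2+b^2+\beta^2)\big).
\end{split}
\end{equation}
By \eqref{Hardy} and the smallness of $P_dr$ we have $D(r)\gtrsim\|r\|_\calE^2$. The Gagliardo--Nirenberg inequality on unit intervals gives $\|R\|_6^6\les\|R\|_{ul}^4\|R\|_{H^1}^2$, and therefore
\begin{equation}\label{GN}
\|r\|_6^6\les\|R\|_{ul}^4(\|r'\|_2^2+\lambda^2).
\end{equation}
Also $|a|\les|F|+\|r\|_\calE^2$. Hence $c(b^2+\beta^2+\|r\|_\calE^2)\le c_QF+C\alpha|F|+C\lambda^2$, and the lemma follows.
\end{proof}

In terms of $r$, equation \eqref{epseq} reads
\begin{equation}\label{req}
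r_s=(A+\calG)r+i|r|^4r+\tilde\ff,\qquad \calG=i(1-\gamma_s)+\frac{\lambda_s}\lambda\Lambda+\frac{\partial_sx_0}\lambda\partial_y,
\end{equation}
where $\tilde\ff=e^{i\Theta}\ff+(e^{i\Theta}Ve^{-i\Theta}-V)r$. The coefficients of $\calG$ are $O(\mu)$, and
\begin{equation}\label{rterms}
\|\tilde\ff\|_{H^1_2}\les\mu n,\qquad \|\tilde\ff\|_{L^2_2}+\|P_dr\|\les\mu n_0,\qquad\|r\|_\infty^4\les\mu^2 .
\end{equation}
A \emph{block} is an $s$-interval $I$ on which the solution lies in $\calT$ and $\int_I\mu\,ds\le1$. Since $|\lambda_s|\les\mu\lambda$ and $|\mu_s|\les\mu^2$, both $\lambda$ and $\mu$ vary by bounded factors on a block, and $|I|\les\mu^{-1}$.

\begin{lemma}\label{block}
On a block, $\|n\|_{L^4_s}\les\mu$. Consequently
\begin{equation}\label{powers}
\int_In\,ds\les\mu^{\frac14},\qquad\int_In^2ds\les\mu^{\frac32},\qquad\int_In^3ds\les\mu^{\frac{11}4}.
\end{equation}
Moreover $\int_In_0^2\,ds+\sup_I\|r\|_2^2\les\sup_I|F|+|M(\psi)-M(Q)|$.
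\end{lemma}

\begin{proof}
Apply \eqref{L4est} to \eqref{req}. By \eqref{rterms}, the terms $\tilde\ff$ and $P_dr$ contribute $\mu^2|I|^{1/4}$, and $|r|^4r$ contributes $\mu^3|I|$. This gives the $L^4$ bound, and \eqref{powers} follows by H\"older's inequality. Similarly \eqref{L2est} gives $\|n_0\|_{L^2}\les\sup\|r\|_2+\|a\|_{L^2}$. Finally, $\|a\|_{L^2}^2\les\sup|a|\les\sup(|F|+\|r\|_2^2)$, and $\|r\|_2^2\sim N(\eps)$ is given by \eqref{Fdef}.
\end{proof}

\begin{lemma}\label{orbital}
There is $\alpha_1>0$ such that, if $\psi\in\calT$ on $[t_0,t_1]$, $\dd(\psi(t_0))\le\alpha_1$ and $\int\mu\lambda\,ds\le\alpha_1$ on this interval, then $\dd(\psi(t_1))\le\alpha/2$.
\end{lemma}

\begin{proof}
Fix $x'$ and let $\chi(x)=(1-\mathrm{dist}(x,[-1,1]\cup[x'-1,x'+1]))_+$. By \eqref{Fdef},
\[
\int\chi^2(x-x_0)|\psi|^2dx=M(Q)+c_QF+N\big(\chi(\lambda\cdot)\eps\big)+O(\lambda).
\]
The $s$-derivative of the left side is $O(\mu\lambda)$, because $\|\mathrm{Im}(\bar\psi\psi_x)\|_1+|\partial_tx_0|\les\mu/\lambda$ by Lemma~\ref{energy}. Also $P_d(\chi(\lambda\cdot)\eps)=O(\lambda)$, $F\ge-C\lambda^2$, and $\lambda(t_1)\les\alpha_1$. Taking the supremum over $x'$, we get $|F|+\|R\|_{ul}^2\les\alpha_1$ at time $t_1$. Now apply Lemma~\ref{energy}.
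\end{proof}

\subsection{The three regimes.}
If we drop the terms controlled by \eqref{powers}, then \eqref{mod} and \eqref{Feq} reduce to
\begin{equation}\label{model}
\lambda_t=-\ell,\qquad\ell_t=F\lambda^{-3},\qquad F_t=0 .
\end{equation}
This system conserves $\Xi:=\ell^2-F\lambda^{-2}$. For the true flow,
\begin{equation}\label{beq}
b_s=F-b^2+O(n^2),\qquad \Xi_s=O(\mu n^2\lambda^{-2}).
\end{equation}
Time reversal, $\psi\mapsto\bar\psi(-t)$, changes the sign of $b$ and preserves $\lambda$ and $F$.

\begin{lemma}\label{collapse}
Let $\psi\in\calT$ on $[t_1,t_2)$, with $F\ge\lambda^2$ and $b\ge0$ at $t_1$. Then on $[t_1,t_2)$
\[
t_2-t\les\lambda^2F^{-\frac12},\qquad\int\mu\lambda\,ds\les\lambda(t_1),\qquad F^{-\frac38}\le F(t_1)^{-\frac38}+C|\log\lambda| .
\]
\end{lemma}

\begin{proof}
As long as $F\ge e^{-5}\lambda^2$ we have $\mu\sim\sqrt F$. Use the time $\tilde\tau=\int\sqrt F\,ds$, counted from $t_1$, and the bounded quantity $\varpi=b/\sqrt F$. Then
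\[
\partial_{\tilde\tau}\varpi=1-\varpi^2+\mathrm{err},\qquad\partial_{\tilde\tau}\log\lambda=-\varpi+\mathrm{err},\qquad\partial_{\tilde\tau}\log F=\mathrm{err}.
\]
By \eqref{powers}, each error has $L^1$ norm $\les\mu^{1/2}\les\alpha^{1/4}$ on unit $\tilde\tau$-intervals. Comparison with $\varpi'=1-\varpi^2$ on successive unit intervals shows that $\varpi\ge-\frac1{10}$ throughout, and $\varpi\ge\frac12$ for $\tilde\tau\ge1$. Over an interval of $\tilde\tau$-length $l$, therefore, $\log\lambda$ increases by at most $1-l/3$, and $\log F$ decreases by at most $1+l/3$. In particular $F\ge e^{-3}\lambda^2$, so that our provisional assumption persists. The first two claims follow from $dt=\lambda^2F^{-1/2}d\tilde\tau$ and $\mu\,ds\sim d\tilde\tau$. For the third, $F^{-3/8}$ changes by $O(1)$ on a block by \eqref{powers}, and $1+\tilde\tau\les|\log\lambda|$.
\end{proof}

Now fix $\ell_*>0$. From here on constants may also depend on $\ell_*$. We choose $\kappa\gg\lambda_*\gg\lambda_{**}$, each small in terms of all earlier constants. An \emph{arc} is a time interval on which
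\[
\psi\in\calT,\qquad\lambda\le\lambda_*,\qquad|F|\le\lambda^2,\qquad|\ell|\ge\ell_*/2 .
\]
On an arc $\mu\sim\lambda$, $|\ell|+|v|\les1$ and $\lambda_t=-\ell+O(\lambda)$. So $\lambda$ is strictly monotone, $|\lambda_t|\sim1$, and each dyadic range of $\lambda$ consists of boundedly many blocks. Let $\bar\lambda$ be the supremum of $\lambda$ on the arc. Summing Lemma~\ref{block} over the blocks, we obtain
\begin{gather}
\osc F\les\bar\lambda^{\frac{11}4},\qquad\osc\Xi+\osc v\les\bar\lambda^{\frac12},\qquad\osc x_0+\int\mu\lambda\,ds\les\bar\lambda,\label{osc}\\
\osc F\les\bar\lambda\,\big(\sup|F|+|M(\psi)-M(Q)|\big).\label{osc2}
\end{gather}
We call a function in $\calT$ \emph{prepared} if
\[
\dd<\alpha_1,\qquad\lambda<\lambda_{**},\qquad|\ell-\ell_*|<\kappa,\qquad|F|<\kappa\lambda^2 .
\]
A solution with a prepared datum is \emph{of type} $(0)$ if it stays in $\calT$ with $|F|<\kappa\lambda^2$ during its whole forward lifespan. It is \emph{of type} $(\pm)$ if there is a first time with $|F|=\kappa\lambda^2$, the \emph{exit time}, and $\pm F>0$ at that time.

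\begin{proposition}\label{trichotomy}
Let $\psi(t_0)$ be prepared. Then $\psi$ is of one of the three types. Until the exit time it follows a decreasing arc, with $\ell=\ell_*+O(\kappa)$ and
\begin{equation}\label{Fslow}
|F(t)-F(t')|\le\tfrac1{200}\kappa\lambda(t')^2\qquad\text{for }t'\le t .
\end{equation}

In type $(0)$ it blows up at a time $T\le t_0+C\lambda_{**}$. Moreover $|F|\les\lambda^{11/4}$, $\|R\|_{H^1}\les1$, the functions $\ell$ and $x_0$ converge, and $\lambda/(T-t)\to\lim\ell$.

In type $(+)$ we have $M(\psi)>M(Q)$. The solution blows up at a time $T\le t_0+C\lambda_{**}$, with $\|\psi_x\|_2\les_\psi|\log(T-t)|^{2/3}(T-t)^{-1/2}$.

In type $(-)$ it exists on $[t_0,t_0+c\lambda_*]$. It scatters if $|F(t_0)|+|M(\psi)-M(Q)|$ is smaller than a constant depending only on $M_0,\ell_*,\kappa,\lambda_*$.
\end{proposition}

\begin{proof}
In all the stages below $\int\mu\lambda\,ds\les\lambda_*$, so Lemma~\ref{orbital} keeps the solution in $\calT$. There $\|\psi_x\|_2\sim\lambda^{-1}$, so it exists as long as $\lambda$ stays away from zero.

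Initially $\Xi=\ell_*^2+O(\kappa)$. By \eqref{osc} and $\ell^2=\Xi+F\lambda^{-2}$, the solution follows a decreasing arc for as long as $-\kappa\lambda^2\le F\le\lambda^2$. This gives the first assertions. In type $(0)$ the lifespan is finite and $\lambda,F\to0$. The remaining claims then follow from \eqref{osc} and Lemma~\ref{energy}.

In type $(+)$, $M(\psi)>M(Q)$ by \eqref{Fdef}. By \eqref{osc}, $F$ stays above half of its exit value on the rest of the arc, so the arc continues until $F=\lambda^2$. From then on Lemma~\ref{collapse} applies. It gives blow-up within a time $O(\lambda_{**})$, and $T-t\les_\psi\lambda^2|\log\lambda|^{4/3}$.

In type $(-)$, let $\lambda_e$ be the scale at the exit time. The solution of \eqref{model} with the exit values is
\[
\lambda^2=\Xi\,(t-t_*)^2+\kappa\lambda_e^2/\Xi .
\]
It turns around and reaches $\lambda=2\lambda_e$ within a time $O(\lambda_e)$. In the variables $t/\lambda_e$, $\lambda/\lambda_e$, $\ell$, $F/\lambda_e^2$, this motion stays in a compact set on which \eqref{model} is smooth, and it covers $O_\kappa(1)$ blocks. By \eqref{powers} the true system differs from \eqref{model} by errors of $L^1$ norm $O_\kappa(\lambda_e^{1/2})$. So the true solution reaches a state with
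\begin{equation}\label{expanding}
\lambda\le3\lambda_{**},\qquad\ell<0,\qquad|F|\le\tfrac12\kappa\lambda^2,\qquad\Xi=\ell_*^2+O(\kappa).
\end{equation}
An increasing arc starts there. On it $|F|\le\frac12\kappa\lambda^2+C\lambda^{11/4}<\kappa\lambda^2$ and $\ell=-\ell_*+O(\kappa)$, by \eqref{osc}. Hence the arc continues until $\lambda=\lambda_*$, which takes a time $\gtrsim\lambda_*$.

Add up \eqref{osc2} on the two arcs and the corresponding bounds for the $O_\kappa(1)$ blocks between them. This gives $\sup|F|\les|F(t_0)|+|M(\psi)-M(Q)|$, and the same bound follows for $|a|+\|\eps\|_2^2$. Suppose that this bound is small. At $\lambda=\lambda_*$ the solution is then $L^2$-close, up to symmetries, to $e^{-iby^2/4}Q$ with $-b\in[\frac12\ell_*\lambda_*,2\ell_*\lambda_*]$. These data form a compact set. They generate solutions of modulus $(1-bt)^{-1/2}Q(y/(1-bt))$, which scatter. So $\psi$ scatters as well.
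\end{proof}

\begin{lemma}\label{entry}
Let $\psi^*$ blow up non-generically at $T$, and let $M_0>M(\psi^*)$. After a rescaling, $|E(\psi^*)|\le\frac12$, and for $t$ near $T$ we have $\psi^*(t)\in\calT$ and $\|R\|_{ul}\le\alpha_1/2$. Moreover $F/\lambda^2\to0$, and $\ell$ tends to a positive limit.
\end{lemma}

\begin{proof}
Given a small $\delta$, rescale so that $|E|\le\frac12$ and $\|\tilde R\|_{ul}\le\delta$ near $T$. Let $\tilde r$ be $\tilde R$ in the frame of \eqref{onebubble}. From $\lambda^2E=E(Q+\tilde r)$ and $E(Q)=0$ we get
\[
\|\tilde r'\|_2^2\les\lambda^2+\int Q|\tilde r|+\|\tilde r\|_6^6 .
\]
Together with \eqref{GN} this gives $\|\tilde r\|_\calE^2\les\lambda^2+\delta$. So, if $\delta$ is small enough, $\psi^*(t)\in\calT$ and $\|R\|_{ul}\le\alpha_1/2$ near $T$. The scale in \eqref{ansatz} still satisfies $\lambda\sim T-t$. In the rest of this proof constants may depend on $\psi^*$.

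Suppose that $F\ge\lambda^2$ at a time $t$ close to $T$. If $b\le0$, apply Lemma~\ref{collapse} backwards in time. It shows that the solution entered $\calT$ after the time $t-C\lambda$, which is false. So $b>0$, and the lemma gives $T-t\les\lambda^2F^{-1/2}$, that is, $F\les\lambda^2$.

Thus $\mu\sim\lambda\sim T-t$, and each dyadic range of $T-t$ consists of boundedly many blocks. Summing \eqref{powers}, we get first $|F|\les\lambda^{11/4}$ and then $\int|\ell_s|\,ds<\infty$. The limit of $\ell$ is positive because $\lambda_t=-\ell+O(\lambda)$.
\end{proof}

\section{The construction of the manifold.}

\subsection{The core analytic Theorem.}
Consider a family of solutions with data $\psi(t_0)+h\dot\psi(t_0)$ in $H^1$. A dot denotes $\partial_h|_{h=0}$ \emph{at fixed} $t$. Put
\[
\theta=\dot\gamma,\qquad\xi=g^{-1}\dot R+\theta K\eps ,
\]
and define $Y=(Y_0,\dots,Y_6)$ by
\begin{equation}\label{Ydef}
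Y=\big(\dot F,\ \lambda^2\dot\ell,\ \lambda\dot\lambda,\ \lambda^3\theta,\ \lambda^2\dot v,\ \lambda\dot x_0,\ \lambda^{\frac32}N(\xi)^{\frac12}\big).
\end{equation}
The first six entries are linear in $\dot\psi$, and the last is a seminorm. Let $B$ be the matrix given by
\[
BY=\Big(0,\ \frac{Y_0}{\ell_*}-2Y_1,\ -\frac{Y_1}{\ell_*}-Y_2,\ -\frac{2Y_2}{\ell_*}-3Y_3,\ -2Y_4,\ \frac{2Y_4}{\ell_*}-Y_5,\ -\frac32Y_6\Big).
\]
On a decreasing arc we use the time $\tau=-\log\lambda$. A \emph{step} is an interval $I$ of $\tau$-length at most two. It consists of boundedly many blocks. Put
\begin{gather*}
G_\nu=\lambda^{-2}(\calL\Pi_\nu r,\Pi_\nu r),\qquad \kappa_I=\sup_I\big(|\ell-\ell_*|+|F|\lambda^{-2}+\lambda^{\frac18}\big),\\
\delta_I=\|\lambda^{-1}n_0\|_{L^\infty(I)}+\|\lambda^{-1}\Pi_1r\|_{L^2_s(I;L^2_{-2})},\qquad Z=\sup_I|Y| .
\end{gather*}

\begin{theorem}\label{core}
The following hold on a decreasing arc, with constants depending only on $M_0$ and $\ell_*$.

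{\rm(a)} For $t_1<t$ and $\nu\ge1$,
\[
G_1(t)\le G_1(t_1)+C\lambda(t_1)^{\frac12},\qquad G_1(t)\les G_\nu(t_1)+\lambda(t_1)^{\frac12}+\frac{\nu}{\tau(t)-\tau(t_1)} .
\]

{\rm(b)} On a step, $\delta_I\les\sup_I(\lambda^{-1}\|\Pi_1r\|_2)^{1/5}+\lambda^{3/4}\les\sup_IG_1^{1/10}+\lambda^{3/4}\les1$.

{\rm(c)} If $[\tau_1,\tau_2]$ is contained in a step $I$, then
\begin{equation}\label{Ysystem}
\Big|Y(\tau_2)-Y(\tau_1)-\int_{\tau_1}^{\tau_2}BY\,d\tau\Big|\les\kappa_IZ+\delta_I\sup_I|Y_3| .
\end{equation}
For the component $Y_3$ the last term may be omitted. For $Y_0$ we also have
\begin{equation}\label{kick}
Y_0(\tau_2)-Y_0(\tau_1)=-\int_{s(\tau_1)}^{s(\tau_2)}\lambda^{-3}Y_3\;d\calC_3(\eps)[\calJ\eps]\,ds+O(\lambda^{\frac12}Z).
\end{equation}
\end{theorem}

We prove this in the next section. The matrix $B$ is triangular, and its kernel is spanned by
\begin{equation}\label{Ystar}
Y^*=\Big(1,\ \frac1{2\ell_*},\ -\frac1{2\ell_*^2},\ \frac1{3\ell_*^3},\ 0,\ 0,\ 0\Big).
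\end{equation}
On the invariant subspace $Y_0=0$ its eigenvalues are $\le-1$. So there is a norm $\|\cdot\|_*$ on $\R^5$ such that
\[
w(Y):=\|(Y_j-Y_0Y_j^*)_{1\le j\le5}\|_*+|Y_6|
\]
satisfies $w(e^{\tau B}Y)\le e^{-3\tau/4}w(Y)$ for $\tau\ge0$, and $w(1,0,\dots,0)\le\frac14$. Note that $w$ is a seminorm in $\dot\psi$, and that $|Y|\sim|Y_0|+w$.

If $\kappa_I+\delta_I$ is small, then \eqref{Ysystem} and Gronwall's inequality give
\[
|Y(\tau_2)-e^{(\tau_2-\tau_1)B}Y(\tau_1)|\les(\kappa_I+\delta_I)|Y(\tau_1)| .
\]
Across a step of length at least $0.99$, the values $(u,w)$ and $(u',w')$ of $(Y_0,w)$ at the two ends therefore satisfy
\begin{equation}\label{recur}
|u'-u|+(w'-\tfrac12w)_+\le\eta\,(|u|+w),\qquad\eta=C(\kappa_I+\delta_I).
\end{equation}
For $\eta\le\frac1{20}$ this has two consequences:
\begin{equation}\label{cone}
w'\le0.6\max(|u|,w);\qquad w<|u|\ \Longrightarrow\ w'<|u'|,\quad 0.9\le u'/u\le1.1 .
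\end{equation}
We fix $\kappa$ so small that its contribution to $\eta$ is less than $\frac1{40}$.

\subsection{Deducing Theorem~\ref{Main} from the core estimates.}

\begin{proposition}\label{manifold}
Let $\psi^*$ blow up at $T^*$, with $|E(\psi^*)|\le\frac12$. Assume that $\psi^*(t)$ is prepared and $\|R\|_{ul}\le\alpha_1/2$ for all $t$ near $T^*$. If $t_0$ is close to $T^*$, then $\psi^*(t_0)$ has a neighborhood $\calU$ of prepared data, and there is $\Psi\in C^1(\calU)$ with $d\Psi\ne0$, such that the type of a solution is the sign of $\Psi$ at its datum.

Moreover, if a variation of $\psi^*$ satisfies $-Y_0\gtrsim|Y|+\lambda^{1/5}$ near $T^*$, then $d\Psi[\dot\psi(t_0)]<0$.
\end{proposition}

\begin{proof}
At a fixed time, $G_\nu\to0$ as $\nu\to\infty$. So Theorem~\ref{core}(a) shows that $G_1\to0$ along $\psi^*$. Choose $t_0$ so that $G_1(t_0)$ and $\lambda_0=\lambda(t_0)$ are very small. Put $e_0=g(t_0)\rho$, and let $X_0$ be a closed complement of $e_0$ in $H^1$. Set
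\[
\calU=\{\psi^*(t_0)+f+he_0:\ f\in X_0,\ \|f\|_{H^1}<\epsilon_0,\ |h|<\tfrac1{10}\kappa\lambda_0^2\}.
\]
For $f=0$ only the parameter $a$ depends on $h$. Hence the variation $e_0$ has $Y=(1+O(\lambda_0),0,\dots,0)$, the energy changes by $O(\kappa)$, and $F=h+O(\lambda_0^{11/4})$. By continuity we can choose $\epsilon_0$ so that the following hold on $\calU$ at time $t_0$. The data are prepared, $|\log(\lambda/\lambda_0)|<0.01$, and $G_1$ is very small. We have $|F-h|<\frac1{100}\kappa\lambda_0^2$. The variation $e_0$ has $Y_0\ge\frac34$ and $w\le\frac12Y_0$.

Let $\lambda_k=\lambda_0e^{-k}$. For $k\ge1$ let $\calU_k\subset\calU$ be the open set of data which reach $\lambda=\lambda_k$, at a time $t_k$, before the exit. Put $\calU_0=\calU$. The functions $F_k=F(t_k)$ are $C^1$ on $\calU_k$. For a variation, let $u_k=dF_k[\dot\psi(t_0)]$ and $w_k=w(Y(t_k))$. Then $u_0=Y_0(t_0)$, and for $k\ge1$, by \eqref{order},
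\[
u_k=Y_0-F_s\dot\lambda/\lambda_s=Y_0+O(\lambda^{-2}n_0^2|Y|)\quad\text{at }t_k .
\]
By Theorem~\ref{core}(a),(b), the numbers $\delta_I$ are very small for all data in $\calU$ until the exit. Thus $(u_k,w_k)$ obeys \eqref{recur} with $\eta=\frac1{20}$, and so it obeys \eqref{cone}. In particular,
\begin{equation}\label{mono}
0.9^k\les\partial_hF_k\les1.1^k\qquad\text{on }\calU_k .
\end{equation}

\emph{The graph.} Put $\varrho_k=\frac1{20}\kappa\lambda_k^2$. For data in $\calU_k$, \eqref{Fslow} has three consequences:
\begin{itemize}
\item if $|F_k|\le\varrho_k$, the datum lies in $\calU_{k+1}$;
\item if $\pm F_k=\varrho_k$, then $\pm F_{k+1}>\varrho_{k+1}$;
\item if $\pm F_k\ge\varrho_k$, the solution is of type $(\pm)$.
\end{itemize}
Fix $f$. By \eqref{mono} and induction, there are nested compact $h$-intervals $J_k$ which $F_k$ maps increasingly onto $[-\varrho_k,\varrho_k]$. Since $|J_k|\les0.9^{-k}\varrho_k\to0$, they shrink to a point $\phi(f)$. The solution is of type $(0)$ for $h=\phi(f)$, and of type $(\pm)$ for $\pm(h-\phi(f))>0$. We put $\Psi=h-\phi(f)$.

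\emph{Regularity.} Let $\phi_k(f)$ be the zero of $F_k$ in $J_k$. By \eqref{Fslow}, any zero of $F_k$ in $\calU_k$ has $|F_j|<\varrho_j$ for all $j\le k$, so it lies in $J_k$. The implicit function theorem now shows that $\phi_k$ is $C^1$, with
\[
d\phi_k(f)=\pi_k(f,\phi_k(f)),\qquad\pi_k:=-\partial_fF_k/\partial_hF_k\in C(\calU_k;X_0^*).
\]
At a point of $\calU_{k+1}$, take a unit vector $f'\in X_0$ and the variation $f'+\pi_{k+1}[f']e_0$. It has $u_{k+1}=0$. By \eqref{cone} this forces $|u_j|\le w_j\le0.6^jw_0$ for all $j\le k$. For $j=0$, our choice of $\calU$ then gives $|\pi_{k+1}[f']|\les1$ and $w_0\les1$. For $j=k$ we use $u_k=(\pi_{k+1}-\pi_k)[f']\,\partial_hF_k$ and \eqref{mono}. The result is
\[
\|\pi_{k+1}-\pi_k\|\les(2/3)^k\qquad\text{on }\calU_{k+1}.
\]
Since $\phi_k\to\phi$ uniformly, $\phi$ is continuous. So $\pi_k(f,\phi(f))$ converges uniformly to a continuous function $\pi(f)$. For $m\ge k$,
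\[
\|d\phi_m(f)-\pi(f)\|\le C(2/3)^k+\|\pi_k(f,\phi_m(f))-\pi_k(f,\phi(f))\| .
\]
Hence $d\phi_m\to\pi$ pointwise and boundedly. Integrating along segments, we see that $\phi\in C^1$ with $d\phi=\pi$.

Finally, at $\psi^*(t_0)$ every variation has $u_k=\big(d\Psi[\dot\psi(t_0)]+O((2/3)^k)\big)\partial_hF_k$. If $d\Psi[\dot\psi(t_0)]\ge0$, then $-u_k\les(11/15)^k$ by \eqref{mono}. But $n_0/\lambda\to0$ along $\psi^*$, so the last hypothesis of the proposition gives $-u_k\gtrsim e^{-k/5}$. As $e^{-1/5}>11/15$, the two bounds are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Rescale as in Lemma~\ref{entry}, and take $\ell_*=\lim\ell$. Then Proposition~\ref{manifold} applies. The flow from time $0$ to time $t_0$ is a local diffeomorphism of $H^1$, and we use it to pull back $\Psi$. The three alternatives follow from Proposition~\ref{trichotomy} and Theorem~\ref{MR}, with $T'=t_0+c\lambda_*$.

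In case $(0)$, $\tilde R$ is bounded in $H^1$ because $R$ is, and because $|a|+|b|+|\beta|\les\lambda$. By \eqref{osc}, the functions $T,\ell_\infty^2,x_\infty$ are uniform limits of the continuous functions $t_k,\Xi(t_k),x_0(t_k)$.

An explicit solution has $F=0$ and $M=M(Q)$. So the smallness conditions in Proposition~\ref{trichotomy} and Theorem~\ref{MR} hold once $\calU$ is small enough.
\end{proof}

\section{The proof of the core analytic estimates, Theorem~\ref{core}.}

Throughout this section $\mu\sim\lambda$, $n\les\lambda$ and $|a|\les\lambda^2$. Time norms are taken with respect to $s$, and Lemma~\ref{block} is used freely.

\subsection{Retrieving control over the high frequencies.}
Let $\zeta=\Pi_\nu r\in X$, so that $\|\zeta\|_{H^1}\les\lambda$ and $\|\zeta\|_{H^1_{-2}}\les n$. Write $c_1=\lambda_s/\lambda<0$. We have $[\Pi^0_\nu,\Lambda]=2(1-\Pi_\nu^0)\Pi^0_\nu$. Hence \eqref{req}, \eqref{rterms} and Lemma~\ref{local} give
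\begin{equation}\label{zetaeq}
\zeta_s=(A+\calG)\zeta+2c_1(1-\Pi^0_\nu)\zeta+f_1+f_2,
\end{equation}
with $\|f_1\|_{H^1_2}\les\lambda n$ and $\|f_2\|_{H^1}\les\lambda^3$, uniformly in $\nu$. Here $f_2=\Pi_\nu(i|r|^4r)$. In the $(t,x)$ variables this is a free Schr\"odinger equation with a source in $H^1$, which justifies the following energy identity. Using $(\calL\zeta,A\zeta)=0$ and $(-\zeta'',\Lambda\zeta)=\|\zeta'\|_2^2$, we find
\[
\lambda^2\partial_sG_\nu=c_1\Big(4\big((1-\partial_y^2)(1-\Pi_\nu^0)\zeta,\zeta\big)-2\|\zeta\|_2^2\Big)+O(\lambda n^2+\lambda^4).
\]
Now $(1-\partial_y^2)(1-\Pi^0_\nu)\ge1$ and $c_1ds=-d\tau$. The error contributes $O(\lambda^{1/2})$ to $G_\nu$ on each step. Therefore
\begin{equation}\label{Gmono}
G_\nu(t)+\int_{\tau(t_1)}^{\tau(t)}\lambda^{-2}\|\Pi_\nu r\|_2^2\,d\tau\le G_\nu(t_1)+C\lambda(t_1)^{\frac12}.
\end{equation}
For $\nu=1$ this gives the first claim in (a). Since $G_1\les1$, it also gives a time $t'\in[t_1,t]$ at which $\lambda^{-2}\|\Pi_1r\|_2^2\les(\tau(t)-\tau(t_1))^{-1}$. Splitting the spectrum at $\Omega=\nu$, we see that
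\[
G_1\les G_\nu+\nu\lambda^{-2}\|\Pi_1r\|_2^2 .
\]
Use this at $t'$, and apply \eqref{Gmono} to $G_\nu$ on $[t_1,t']$ and to $G_1$ on $[t',t]$. This proves (a).

For (b), apply \eqref{L2est} to \eqref{zetaeq} with $\nu=1$, placing the term $2c_1(1-\Pi^0_1)\zeta$ in $L^1L^2$. We get $\|\zeta\|_{L^2L^2_{-2}}\les\sup_I\|\zeta\|_2+\lambda^{7/4}$. By \eqref{Hardy},
\[
n_0\les\lambda^2+\vartheta^{\frac14}\lambda+\vartheta^{-1}\|\zeta\|_2 .
\]
Optimizing in $\vartheta$ proves (b).

\subsection{Retrieving control over the variation of the radiation.}
We work on a step $I$. By \eqref{Ydef},
\[
|\theta|\le\lambda^{-3}Z,\qquad|\dot\lambda|+|\dot x_0|+|\dot b|+|\dot\beta|\les\lambda^{-1}Z .
\]
Hence $g^{-1}\dot g=i\theta+\Gamma$, where $\Gamma$ is a combination of $i,\Lambda,\partial_y,iy,iy^2$ with coefficients $O(\lambda^{-2}Z)$. Differentiating $R=g\eps$, we obtain
\begin{equation}\label{epsdot}
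\dot\eps=-\theta\calJ\eps+\xi-\Gamma\eps .
\end{equation}
Since $P_d\dot\eps=0$, it follows that $\|P_d\xi\|\les\lambda^{-2}nZ$, and so $\|\xi\|_2\les\lambda^{-3/2}Z$. Let
\[
n'=|\dot a|+\|\xi-\Gamma\eps\|_{L^2_{-6}} .
\]
As $F-a$ has order two, $|\dot a|\le Z+Cn(n'+|\theta|n)$. Thus
\begin{equation}\label{nprime}
n'\les\|\xi\|_{L^2_{-2}}+(1+\lambda^{-2}n)Z\les\lambda^{-\frac32}Z .
\end{equation}
By \eqref{order} and \eqref{fbound}, we have for every $\Phi$ of order two
\begin{equation}\label{crude}
|\dot\Phi|+\|\dot\ff\|_{L^2_2}\les n(n'+|\theta|n)\les\lambda^{-2}nZ .
\end{equation}
The dot commutes with $\partial_t=\lambda^{-2}\partial_s$. So the first equation in \eqref{mod} gives
\begin{equation}\label{thetas}
\theta_s=-2\dot\lambda/\lambda+O(\lambda^{-1}Z)=O(\lambda^{-2}Z).
\end{equation}

Equation \eqref{epseq} says that $R_t=iR_{xx}+i|R|^4R+\lambda^{-2}g(V\eps+\ff)$. Differentiate this in $h$. For $\xi^0=g^{-1}\dot R$ we obtain
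\begin{align*}
(\partial_s-A-\calM)\xi^0={}&\theta[i,V]\eps+[\Gamma,V]\eps+\dot\ff+(i\theta+\Gamma)\ff\\
&-2(\dot\lambda/\lambda)(V\eps+\ff)+O(|\eps|^4|\xi^0|).
\end{align*}
The first term on the right is too large. However, $\calJ$ commutes with $A$, so that $[K,A]=-[i,V]$. Hence
\[
(\partial_s-A-\calM)(\theta K\eps)=-\theta[i,V]\eps+\theta_sK\eps+\theta\big([K,\calM]\eps+K(i|\eps|^4\eps+\ff)\big).
\]
The bad term cancels in the sum. Recalling \eqref{crude}, \eqref{thetas} and $|\theta|n^2\les\lambda^{-2}nZ$, we arrive at
\begin{equation}\label{xieq}
\xi_s=(A+\calM)\xi+f_1+f_2,\qquad\|f_1\|_{L^2_2}\les\lambda^{-2}nZ,\qquad\|f_2\|_2\les\lambda^2\|\xi\|_2 .
\end{equation}
In particular $\|f_1\|_{L^2L^2_2}\les\lambda^{-5/4}Z$.

As in \eqref{req}, the function $z=e^{i\Theta}\xi$ solves an equation of the form in Proposition~\ref{linear}. The additional source $(e^{i\Theta}Ve^{-i\Theta}-V)z$ and the difference $P_d(z-\xi)$ are both $O(\lambda\|\xi\|_2)$ in $L^2_2$. So \eqref{L2est} and \eqref{nprime} yield
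\begin{equation}\label{xismooth}
\|\xi\|_{L^2L^2_{-2}}+\|n'\|_{L^2}\les\lambda^{-\frac32}Z .
\end{equation}
Now apply \eqref{Nid} to \eqref{xieq}. The coefficients of $\calM$ are $O(\lambda^2)$, and therefore
\[
\osc_IN(\xi)\les\lambda\sup_I\|\xi\|_2^2+\|\xi\|_{L^2L^2_{-2}}\|f_1\|_{L^2L^2_2}\les\lambda^{-\frac{11}4}Z^2 .
\]
Hence $Y_6(\tau)=e^{-\frac32(\tau-\tau_1)}Y_6(\tau_1)+O(\lambda^{1/8}Z)$. This gives the last component of \eqref{Ysystem}.

\subsection{Retrieving control over the variation of the parameters.}
Write $a+m_4=F+\mathcal B$, where $\mathcal B$ has order two. Express \eqref{mod} and \eqref{Feq} in the time $t$, differentiate in $h$, and use \eqref{crude}. With $c_1=\lambda_s/\lambda$ the result is
\begin{align*}
\partial_sY_0&=\dot\calC+O(\lambda^{-2}n^3Z),\\
\partial_sY_1&=2c_1Y_1+\lambda Y_0+\lambda\dot{\mathcal B}+O((n+\kappa_I\lambda)Z),\\
\partial_sY_2&=c_1Y_2-\lambda Y_1+O(nZ),\\
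\partial_sY_3&=3c_1Y_3-2\lambda Y_2+O(\lambda^2Z),\\
\partial_sY_4&=2c_1Y_4-\lambda\dot m_3+O(nZ),\\
\partial_sY_5&=c_1Y_5+2\lambda Y_4+O(nZ).
\end{align*}
We have $c_1ds=-d\tau$ and $\lambda\,ds=(\ell_*^{-1}+O(\kappa_I))d\tau$. By \eqref{powers}, all the $O$-terms integrate to $O(\kappa_IZ)$, and the first of them to $O(\lambda^{3/4}Z)$. It remains to treat $\dot\calC$, and $\lambda\dot\Phi$ for $\Phi=\mathcal B,m_3$. By \eqref{order} and \eqref{epsdot},
\begin{align*}
\lambda\dot\Phi&=-\lambda\theta\,d\Phi_2(\eps)[\calJ\eps]+O(\lambda nn'+nZ),\\
\dot\calC&=-\theta\,d\calC_3(\eps)[\calJ\eps]+O(n^2n'+\lambda^{-1}n^2Z).
\end{align*}
By \eqref{xismooth} and Lemma~\ref{block}, these errors integrate to $O(\lambda^{1/4}Z)$ and $O(\lambda^{1/2}Z)$ respectively. In particular \eqref{kick} is proved.

The two main terms are time derivatives, up to high frequencies. Put $q=(\Omega+1)^{-1}\eps$ and $\tilde\zeta=\Pi_1\eps$. Both are $O(n)$ in $H^1_{-4}$ and $O(n_0)$ in $L^2_{-2}$. By \eqref{epseq},
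\[
\eps=2q+\tilde\zeta,\qquad q_s=-\calJ(q+\tilde\zeta)+O(n^2)\quad\text{in }L^2_{-20}.
\]
Comparing $\eps$ with $r$, we also have $\|\tilde\zeta\|_{L^2L^2_{-4}}\les\lambda\delta_I+\lambda^{7/4}$. Regard $\Phi_2$ as a symmetric bilinear form. Expanding both sides, one checks that
\begin{align*}
\Phi_2(\eps,\calJ\eps)&=-\partial_s\big[\Phi_2(q,q)-\Phi_2(\calJ q,\calJ q)\big]+\Phi_2(\tilde\zeta,\calJ\tilde\zeta)+O(n^3),\\
d\calC_3(\eps)[\calJ\eps]&=-\partial_s\,\calC_3(2q)+O\big(n^2\|\tilde\zeta\|_{L^2_{-4}}+n^4\big).
\end{align*}
Multiply the first identity by $\lambda\theta=\lambda^{-2}Y_3$ and the second by $\theta=\lambda^{-3}Y_3$, and integrate by parts. The boundary terms are $O(\lambda^{-2}n_0^2|Y_3|)=O(\delta_I^2\sup|Y_3|)$. By \eqref{thetas}, the terms where $\partial_s$ falls on the coefficient are $O(Z\lambda^{-1}\int n^2)=O(\lambda^{1/2}Z)$. The same bound holds for the contributions of $n^3$ and $n^4$. The terms containing $\tilde\zeta$ are bounded by
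\[
\sup_I|Y_3|\,\Big(\lambda^{-2}\|\tilde\zeta\|_{L^2L^2_{-4}}^2+\lambda^{-3}\|n\|_{L^4}^2\|\tilde\zeta\|_{L^2L^2_{-4}}\Big)\les(\delta_I+\lambda^{\frac34})\sup_I|Y_3| .
\]
This proves \eqref{Ysystem}, and completes the proof of Theorem~\ref{core}.\qed

\section{Below the energy space; the proof of Theorem~\ref{Sharp}.}

\subsection{The resonance does not vanish.}
For $f\in X\cap H^1$ put
\[
\calK(f)=\int_\R d\calC_3(e^{sA}f)[\calJ e^{sA}f]\,ds .
\]
By \eqref{Kato} this is a continuous cubic form. The next lemma is a condition of the Fermi golden rule type, and we verify it by letting two of the three frequencies tend to infinity.

\begin{lemma}\label{FGR}
There is a Schwartz function $f\in X$ with $\calK(f)>0$.
\end{lemma}

\begin{proof}
Otherwise $\calK\equiv0$, by oddness and density. Put $\mathcal I(f)=\int\calP(e^{sA}f)\,ds$. By \eqref{C3},
\[
\partial_\vartheta^2\,\mathcal I(e^{\vartheta\calJ}f)=\tfrac12c_Q\calK(e^{\vartheta\calJ}f)=0 .
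\]
So $\vartheta\mapsto\mathcal I(e^{\vartheta\calJ}f)$ is affine. It changes sign under $\vartheta\mapsto\vartheta+\pi$, and hence $\mathcal I\equiv0$. By polarization, any two solutions $z,\tilde z$ of $z_s=Az$ in $X\cap H^1$ satisfy
\begin{equation}\label{polar}
\iint Q^3\Big(4\,\mathrm{Re}\,z\,(\mathrm{Re}\,\tilde z)^2+2\,\mathrm{Re}\,z\,|\tilde z|^2+4\,\mathrm{Re}\,\tilde z\;\mathrm{Re}(\bar z\tilde z)\Big)\,dy\,ds=0 .
\end{equation}

Let $\phi(s)=\int\hat\phi(\omega)e^{-i\omega s}d\omega$ with $\hat\phi\in C_c^\infty$. For large $k$ define
\begin{gather*}
z_k^0=\int\hat\phi(\omega)e^{i\sqrt{k^2+\omega}\,y-i(k^2+1+\omega)s}d\omega,\qquad z_k^1=\phi(s)e^{iky-i(k^2+1)s},\\
\tilde z_k=P_cz^0_k+\int_{-\infty}^se^{(s-s')A}P_cVz_k^0(s')\,ds' .
\end{gather*}
Then $\partial_sz^0_k=A_0z^0_k$, and $\tilde z_k$ solves $z_s=Az$ in $X\cap H^1$. We claim that $\tilde z_k-z_k^1\to0$ in $L^2_sL^2_{-2}$.

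By Plancherel's theorem, $\|z_k^0-z_k^1\|_{L^2_s}\les|y|/k$. Also $P_dz^1_k\to0$ in $L^2_s$. For $s\ne0$ the operator $e^{sA}P_c:L^2_2\to L^2_{-2}$ is Hilbert--Schmidt, by Theorem~\ref{known}(iii). Hence
\[
\sup_\vartheta\|e^{sA}P_cVe^{i(ky+\vartheta)}\|_{L^2_{-2}}
\]
tends to zero for each $s\neq0$, and it is $O(\la s\ra^{-3/2})$. So it tends to zero in $L^1_s$, and Young's inequality proves the claim.

Insert $\tilde z_k$ and $z=e^{sA}f$ in \eqref{polar}, and let $k\to\infty$. The Riemann--Lebesgue lemma gives $6\int|\phi(s)|^2(Q^3,e^{sA}f)\,ds=0$. Letting $|\phi|^2$ approximate a Dirac mass, we find $Q^3\perp X$, that is, $Q^3\in i\calN$. Then $Q^3$ would be a combination of $Q,yQ,y^2Q$, which is absurd.
\end{proof}

\subsection{A wave which meets the soliton shortly before blow-up.}
Take $M_0=2M(Q)$. Fix a small multiple $f$ of the function in Lemma~\ref{FGR}, and then a small $\ell_*$ with
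\begin{equation}\label{choice}
\calK(f)\ge9\ell_*^3 .
\end{equation}
Fix $\kappa,\lambda_*,\lambda_{**}$ as before, and a small $\lambda_0<\lambda_{**}$. For $\hat\lambda\to0$ consider, at $s=0$, the data \eqref{ansatz} with
\[
\lambda=\hat\lambda,\qquad b=\ell_*\hat\lambda,\qquad\gamma=\beta=x_0=0,\qquad\eps=\hat\lambda f,
\]
where $a$ runs through the interval on which $|F|\le\frac12\kappa\hat\lambda^2$. By \eqref{Eid} they have $|E|\le\frac12$, and they are prepared. By \eqref{Fslow}, a solution is of type $(\pm)$ exactly when $\pm F>\frac14\kappa\lambda^2$ at some time before the exit. These are open conditions, and they hold at the two ends of the interval. So we can choose $a$ such that the solution $\psi$ is of type $(0)$.

The time-reversed datum satisfies \eqref{expanding}. Hence the arc extends backwards until $\lambda=\lambda_0$. We call this time $t=0$, and put $\varphi=\psi|_{t=0}$. By \eqref{osc} and \eqref{osc2}, and since $M(\psi)-M(Q)=O(\hat\lambda^2)$, we have for all $t\ge0$
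\begin{equation}\label{allt}
|F|\les\lambda^{\frac{11}4},\qquad|\ell-\ell_*|\les\lambda^{\frac12}+\hat\lambda^{\frac12},\qquad|F|+|a|+\|r\|_2^2\les\hat\lambda^2 .
\end{equation}
So $\psi$ satisfies the hypotheses of Proposition~\ref{manifold}. The data $\varphi$ are bounded in $H^1$. Along a sequence $\hat\lambda_j\to0$ they converge in $L^2$ to some $gQ$ with $b>0$, which is the datum $S(0)$ of an explicit solution. These are our $\varphi_j$.

From now on $o(1)$ denotes a quantity which tends to zero when first $\hat\lambda\to0$ and then $L\to\infty$.

\begin{lemma}\label{window}
For each $L$, $r/\hat\lambda\to e^{sA}f$ in $C([-L,L];L^2)$ as $\hat\lambda\to0$. Moreover $\delta_I\le o(1)+C\lambda^{3/4}$, uniformly for steps $I\subset\{|s|\ge L\}$.
\end{lemma}

\begin{proof}
Let $L'$ be large. Where $\lambda\ge L'\hat\lambda$, we have $\lambda^{-1}\|\Pi_1r\|_2\les1/L'$ by \eqref{allt}. Where $\lambda\le\hat\lambda/L'$, use Theorem~\ref{core}(a) from $s=0$, with $\nu=\sqrt{\log L'}$. Since $r(0)/\hat\lambda\to f$ in $H^1$, it gives
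\[
\limsup_{\hat\lambda\to0}\ \sup G_1\les\|\Pi_\nu f\|_{H^1}^2+\nu^{-1}.
\]
Both bounds tend to zero as $L'\to\infty$. In view of Theorem~\ref{core}(b), it remains to treat the range $\hat\lambda/L'\le\lambda\le L'\hat\lambda$ for fixed $L'$.

This range consists of $O_{L'}(1)$ blocks. By \eqref{req} and \eqref{rterms}, $z=r/\hat\lambda$ satisfies the hypotheses of Proposition~\ref{linear} there, and the last three terms in \eqref{L2est} are $O_{L'}(\hat\lambda^{3/4})$. The function $e^{sA}f$ is Schwartz, locally uniformly in $s$. So \eqref{L2est}, applied to $z-e^{sA}f$, proves the first claim.

By Lemma~\ref{group}, $\|Ve^{sA}f\|_2$ is integrable in $s$. Hence $e^{-sA_0}e^{sA}f$ has an $L^2$ limit $f_+$ as $s\to\infty$. Take $\tilde f$ with Fourier transform in $C_c^\infty(\R\setminus\{0\})$, and solve $\tilde z_s=(A_0+\calG)\tilde z$ with $\tilde z(0)=\tilde f$. This is a free wave, seen in a frame whose scale and center stay in a compact set depending on $L'$. Therefore
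\[
\|\tilde z(s)\|_{L^2_{-2}}\les_{\tilde f,L'}\la s\ra^{-2},\qquad \tilde z(L)\to e^{LA_0}\tilde f\ \text{ in $L^2$ as }\hat\lambda\to0 .
\]
Apply \eqref{L2est} to $z-\tilde z$, starting from $s=L$. The additional terms $V\tilde z$ and $P_d\tilde z$ contribute $o(1)$. So the norm of $z$ in $(L^2_s\cap L^\infty_s)L^2_{-2}$, taken over the part $s\ge L$ of our range, is at most $C_{L'}\|f_+-\tilde f\|_2+o(1)$. As $\tilde f$ is arbitrary, this norm is $o(1)$. The part $s\le-L$ is treated in the same way.
\end{proof}

\subsection{The reversal of the unstable direction.}
Let $e\in H^1$ with $(e,S(0))>0$, and consider the variation with $\dot\psi|_{t=0}=e$. By \eqref{allt} and Lemma~\ref{window}, the recursion \eqref{recur} holds outside the window $|s|\le L$, with
\[
\eta\le o(1)+C\lambda^{\frac18}\le\tfrac1{20}.
\]
Here we use that $\lambda_0$ is small.

\emph{Before the window.} By \eqref{Fdef} and conservation of mass,
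\[
c_QY_0=2(\varphi,e)-2(R,\dot R)-2(K\eps,i\dot\eps).
\]
During any fixed number of unit steps $Y$ stays bounded, and $\|R\|_2\les\hat\lambda$. So there $Y_0\to2(S(0),e)/c_Q>0$ as $\hat\lambda\to0$. Since $w'\le0.55w+0.05|Y_0|$, we have $w<Y_0$ after a fixed number of steps. By \eqref{cone} this persists up to $s=-L$. On each further step, \eqref{recur} gives $w'/Y_0'\le\frac59\,w/Y_0+3\eta$. The number of steps tends to infinity, so $w/Y_0=o(1)$ at $s=-L$. After multiplying the variation by a positive number, we may assume that
\[
Y=Y^*+o(1)\qquad\text{at }s=-L .
\]

\emph{In the window.} Its $\tau$-length is $O(L\hat\lambda)$, and there $\kappa_I=o(1)$ and $\delta_I\les1$. So Theorem~\ref{core}(c) gives
\[
\osc Y_3=o(1)Z,\qquad Z\les1+o(1)Z+\sup|Y_3| .
\]
Hence $Z\les1$, uniformly in $L$, and $Y_3=(3\ell_*^3)^{-1}+o(1)$ by \eqref{Ystar}. Also $\int\lambda^{-3}n_0^2n\,ds\les1$ on the window, by Lemma~\ref{block} and \eqref{allt}. Now \eqref{kick}, Lemma~\ref{window} and \eqref{choice} yield
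\[
Y_0\big|_{s=L}=1-\frac{\calK(f)}{3\ell_*^3}+o(1)\le-1 .
\]

\emph{After the window.} Here $\eta=o(1)$, and initially $w\les1$. So after a fixed number of steps $w<-Y_0$. We now fix $L$ large and take $\hat\lambda$ small. By \eqref{cone}, $-Y_0\gtrsim|Y|+\lambda^{1/5}$ up to the blow-up time, because $0.9>e^{-1/5}$. Proposition~\ref{manifold} shows that $d\Psi[\dot\psi(t_0)]<0$. For small $h>0$, therefore, $\varphi\pm he$ generates a solution of type $(\mp)$. By \eqref{allt}, the smallness conditions in Proposition~\ref{trichotomy} and Theorem~\ref{MR} hold. Thus $\varphi+he$ leads to scattering, and $\varphi-he$ leads to \eqref{loglog}.

Finally, suppose that a Lipschitz graph as in Theorem~\ref{Sharp} exists. The signed height above the graph increases strictly along an open cone of directions in $H^\sigma$. Choose $e\in H^1$ in this cone with $(e,S(0))\ne0$. If an $H^1$ datum $\psi_0$ in the neighborhood blows up, its height is nonnegative, and so $\psi_0+he$ blows up for small $h>0$. When $(e,S(0))<0$ this fails for $\psi_0=S(0)$, since $M(S(0)+he)<M(Q)$. When $(e,S(0))>0$ it fails for $\psi_0=\varphi_j$ with $j$ large. This contradiction completes the proof of Theorem~\ref{Sharp}.\qed

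\end{document}
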